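\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{examples}[thm]{Examples}
\newtheorem{question}[thm]{Question}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\U}{\mathrm U}
\newcommand{\PL}{\mathsf{PL}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\hs}[1]{\lVert #1\rVert_{\mathrm{HS}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Uniform stability for groups satisfying a law}
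\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F50, 39B82, 22D10, 60B15}
\keywords{Ulam stability, group laws, Burnside groups, Poisson boundary}

\begin{abstract}
We prove that every group satisfying a non-trivial law is uniformly flexibly stable, both for unitary matrices in the normalized Hilbert--Schmidt norm and for permutations in the Hamming metric. The estimates are linear, with constants independent of the group and of the law. It suffices that the law hold modulo an amenable normal subgroup, and only with positive probability along a random walk. This extends the stability theorems for amenable groups to a class containing all free Burnside groups and all Tarski monsters of finite exponent.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Ulam \cite{Ulam} asked when a map between groups which is multiplicative up to a uniformly small error must be close to a homomorphism. For unitary groups with the operator norm, Kazhdan \cite{Kaz} gave a positive answer whenever the domain is amenable. For non-abelian free groups the answer is negative already in dimension one, see \cite{Rolli,BOT}.

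Two other metrics are central to the approximation theory of groups: the normalized Hilbert--Schmidt metric on $\U(n)$ and the normalized Hamming metric on $\Sym(n)$. For these one allows the homomorphism to act on a slightly larger space, and one speaks of \emph{uniform flexible stability}. Gowers and Hatami \cite{GH} proved it in the Hilbert--Schmidt metric for finite groups, and De Chiffre, Ozawa and Thom \cite{DOT} for amenable groups. Becker and Chapman \cite{BC} proved it in the Hamming metric for amenable groups. They also showed that the enlargement is necessary even for $\mathbb Z$, and that non-abelian free groups are not stable.

The positive results beyond amenability that we know of use large amenable subgroups or many commutation relations. Becker and Chapman treat $\mathrm{SL}_r(\mathbb Z)$, $r\geq3$, through bounded generation. The cohomological method of Glebsky, Lubotzky, Monod and Rangarajan \cite{GLMR} covers many higher rank lattices, and Fournier-Facio and Rangarajan \cite{FFR} applied it to lamplighters and Thompson groups. That method concerns submultiplicative norms, which excludes the two metrics above.

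This leaves the basic non-amenable groups without free subgroups undecided. Are the free Burnside groups stable? Is a Tarski monster stable, although its proper subgroups all have order $p$? Calegari's theorem \cite{Cal}, that stable commutator length vanishes in the presence of a law, suggests that a law should obstruct the known constructions of instability. To our knowledge, however, no non-amenable group satisfying a law has been shown to be uniformly flexibly stable in either metric. We prove that all of them are, in both.

\subsection*{Statement of results}
A group satisfies a \emph{law} if some non-trivial word $w$ in a free group $\mathbb F_r$ vanishes identically on it. Our hypothesis is weaker.

\begin{notation}
A group $\G$ satisfies \emph{condition $\PL$} if it has an amenable normal subgroup $N$ for which one of the following holds:
\begin{itemize}
\item $\G/N$ satisfies a law;
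\item $\G$ is countable, and there are a symmetric probability measure $\mu$ on $\G$ with generating support and a word $1\neq w\in\mathbb F_r$ such that
\begin{equation}\label{eq:PL}\tag{$*$}
\limsup_{t\to\infty}\PP\big(w(x_t^{(1)},\dots,x_t^{(r)})\in N\big)>0,
\end{equation}
where $x_t^{(1)},\dots,x_t^{(r)}$ are independent with law $\mu^{*t}$.
\end{itemize}
For countable groups the first alternative implies the second. Throughout, $\hs{x}=\Tr(x^*x)^{1/2}$ is the \emph{unnormalized} Hilbert--Schmidt norm.
\end{notation}

\begin{main}\label{main:HS}
Let $\G$ satisfy condition $\PL$, and let $f:\G\to\U(n)$ be a map such that
\[
\hs{f(gh)-f(g)f(h)}\leq D\qquad\text{for all }g,h\in\G.
\]
Then there are an integer $m$ with $n\leq m\leq n+16D^2$ and a homomorphism $\rho:\G\to\U(m)$ such that
\[
\hs{\rho(g)-f(g)\oplus 1_{m-n}}\leq 66D\qquad\text{for all }g\in\G.
\]
\end{main}

Taking $D=\varepsilon\sqrt n$ gives the normalized statement: an $\varepsilon$-homomorphism is $66\varepsilon$-close to a representation of dimension at most $(1+16\varepsilon^2)n$.

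\begin{main}\label{main:perm}
There is an absolute constant $C$ with the following property. Let $\G$ satisfy condition $\PL$, let $\Omega$ be a finite set, and let $f:\G\to\Sym(\Omega)$ be a map such that
\[
|\{x\in\Omega: f(gh)x\neq f(g)f(h)x\}|\leq k\qquad\text{for all }g,h\in\G.
\]
Then $\G$ acts on a set $\Omega'\supset\Omega$ with $|\Omega'\setminus\Omega|\leq Ck$ in such a way that
\[
|\{x\in\Omega: g\cdot x\neq f(g)x\}|\leq Ck\qquad\text{for all }g\in\G.
\]
\end{main}

One may take $C=10^{10}$. Theorem \ref{main:perm} is deduced from Theorem \ref{main:HS} by an argument valid for every group (Proposition \ref{prop:transfer}). In particular, uniform flexible stability in the Hilbert--Schmidt metric always implies uniform flexible stability in permutations.

For groups of finite exponent the theorems describe all uniform approximate homomorphisms in terms of one finite group.

\begin{mcor}\label{cor:burnside}
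Let $\G$ be a finitely generated group of finite exponent, and let $G$ be its largest finite quotient. The representation in Theorem \ref{main:HS} and the action in Theorem \ref{main:perm} factor through $G$. In particular, if $\G$ is a Tarski monster of finite exponent, then $\hs{f(g)-1}\leq66D$ for all $g$ in the first case, and each $f(g)$ moves at most $Ck$ points in the second.
\end{mcor}

The proof of Theorem \ref{main:HS} begins with the averaging of \cite{Sht,BOT,DOT}, which turns an approximate representation into a positive definite kernel. As there is no invariant mean, we get one kernel for each point of a Poisson boundary. Comparing these kernels produces a unitary connection over the boundary, whose holonomy around triangles is the obstruction to stability. This is a non-abelian analogue of the boundary description of second bounded cohomology by Burger and Monod \cite{BM}. We use the ergodic properties of the boundary found by Kaimanovich \cite{Kai} and by Bader and Furman \cite{BF}.

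The remaining steps have to cope with holonomy that is small only on average over the dimensions. A minimax argument discards a few dimensions and weights the others, so that the holonomy cannot be shifted without increasing its supremum. This extremality propagates along a broken path made of long independent random steps, much as a local geodesic in a hyperbolic space is a quasi-geodesic. A law closes the path up, and this forces the holonomy to vanish.

\subsection*{Outline of the paper}
Section \ref{sec:background} collects the facts about boundaries that we need and constructs the connection. Section \ref{sec:technical} shows that under condition $\PL$ a connection with small holonomy is flat outside a summand of small rank. Section \ref{sec:stability} contains the proofs of the results stated above.

\section{Background and Methods}\label{sec:background}

\subsection{Two facts about Hilbert--Schmidt operators}
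Write $s_1(x)\geq s_2(x)\geq\cdots$ for the singular values of a Hilbert--Schmidt operator $x$, padded with zeros. Mirsky's inequality \cite{Mir} states that
\begin{equation}\label{eq:mirsky}
\sum_i|s_i(x)-s_i(y)|^2\leq\hs{x-y}^2.
\end{equation}

A non-empty bounded subset $S$ of a Hilbert space has a unique \emph{circumcenter} $c$, the minimizer of $r(x)=\sup_{y\in S}\|x-y\|$. It lies in the closed convex hull of $S$, and $r(c)\leq\operatorname{diam}S$. Taking circumcenters commutes with surjective isometries. Moreover $r(x)^2\geq r(c)^2+\|x-c\|^2$ for all $x$. Hence, in a separable Hilbert space, the circumcenter of a bounded countable family of measurable functions is measurable.

\subsection{Groups satisfying condition $\PL$}

\begin{examples}
The following groups satisfy condition $\PL$.
\begin{enumerate}
\renewcommand{\labelenumi}{{\bf\alph{enumi}.}}
\item Amenable groups, by taking $N=\G$.
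\item Groups of finite exponent. These include the free Burnside groups, which are non-amenable for rank at least two and odd exponent at least $665$ \cite{Adi}, and Ol'shanskii's Tarski monsters of large prime exponent \cite{Ols}.
\item The finitely presented non-amenable groups of Ol'shanskii and Sapir \cite{OS}, which are extensions of a group of finite exponent by $\mathbb Z$.
\item Restricted wreath products $A\wr\Lambda$, where $A$ is amenable and $\Lambda$ satisfies a law.
\item Groups satisfying a law with positive probability along a symmetric random walk. Such probabilistic laws are studied in \cite{ABGK}.
\end{enumerate}
\end{examples}

\subsection{The boundary}\label{sec:boundary}
Until the end of Section \ref{sec:technical} we fix a countable group $\G$, an amenable normal subgroup $N$, and a symmetric probability measure $\mu$ on $\G$ with generating support. We write $x_t$ for a random element with law $\mu^{*t}$.

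Let $(B,\nu)$ be the Poisson boundary of the induced random walk on $\G/N$, regarded as a $\G$-space on which $N$ acts trivially. We use the following standard properties \cite{KV}. The space $(B,\nu)$ is a standard probability space, the action is non-singular, and $\mu*\nu=\nu$. The Poisson transform
\[
\mathcal P\varphi(g)=\int\varphi(g\xi)\,d\nu(\xi)
\]
is an equivariant unital order isomorphism from $L^\infty(B)$ onto the bounded harmonic functions on $\G/N$. Along almost every sample path, $\mathcal P\varphi$ converges to the value of $\varphi$ at the limit point of the path, and this limit point has law $\nu$.

Identities between functions on $B^k$ are understood almost everywhere for $\nu^k$.

\begin{prop}\label{prop:boundary}
\leavevmode
\begin{enumerate}
\item There is a $\G$-equivariant unital positive linear map $\mathsf M:\ell^\infty(\G)\to L^\infty(B)$.
\item Let $F$ be a bounded measurable function from $S\times B$ to a separable Hilbert space, where $S$ is a standard Borel space. Let $\Theta,x_t,Y,Y'$ be independent, where $\Theta$ has a fixed law on $S$ and $Y,Y'$ have law $\nu$. Then
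\[
\lim_{t\to\infty}\EE\|F(\Theta,x_tY)-F(\Theta,x_tY')\|^2=0.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Averaging over the cosets of $N$ with an invariant mean gives an equivariant unital positive map $\ell^\infty(\G)\to\ell^\infty(\G/N)$. For $\psi\in\ell^\infty(\G/N)$, a Banach limit in $t$ of $g\mapsto\EE\psi(gx_t)$ is a bounded harmonic function. Compose these two operations with $\mathcal P^{-1}$.

(2) For a scalar function $\varphi\in L^\infty(B)$ we have
\[
\EE|\varphi(x_tY)-\varphi(x_tY')|^2=2\int|\varphi|^2\,d\nu-2\,\EE|\mathcal P\varphi(x_t)|^2\longrightarrow0.
\]
Apply this to each coordinate of $F(\theta,\cdot)$, and use dominated convergence in the coordinate and in $\theta$.
\end{proof}

A \emph{unitary cocycle} on a separable Hilbert space $H$ is a measurable map $\alpha:\G\times B\to\U(H)$ with $\alpha(gh,\xi)=\alpha(g,h\xi)\alpha(h,\xi)$. The next lemma is a case of the relative isometric ergodicity of Bader and Furman \cite{BF}; see also \cite{Kai}. We include the short proof.

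\begin{lem}\label{lem:ergodic}
Let $\alpha$ be a unitary cocycle on $H$, and let $F:B^2\to H$ be bounded and measurable with $F(g\xi,g\eta)=\alpha(g,\xi)F(\xi,\eta)$ for all $g$. Then $F(\xi,\eta)$ does not depend on $\eta$. In particular, $\G$ acts ergodically on $B^2$ and on $B$.
\end{lem}

\begin{proof}
Take $\Theta,Y,Y'$ with law $\nu$, independent of each other and of $x_t$. By equivariance,
\[
\|F(\Theta,x_tY)-F(\Theta,x_tY')\|=\|F(x_t^{-1}\Theta,Y)-F(x_t^{-1}\Theta,Y')\|.
\]
The left side tends to $0$ in $L^2$ by Proposition \ref{prop:boundary}. Since $\mu$ is symmetric, $(x_t^{-1}\Theta,Y,Y')$ has law $\nu^3$, so the law of the right side does not depend on $t$. Hence it vanishes. For the last assertion, apply this with trivial $\alpha$ in each of the two variables.
\end{proof}

We will apply the lemma to cocycles acting by conjugation on spaces of Hilbert--Schmidt operators.

\subsection{A connection arising from an approximate representation}

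\begin{definition}
A \emph{connection of rank $m$} is a pair $(\alpha,T)$, where $\alpha:\G\times B\to\U(m)$ is a unitary cocycle and $T:B^2\to\U(m)$ is a measurable map such that
\begin{equation}\label{eq:connection}
T(\eta,\xi)=T(\xi,\eta)^*,\qquad T(g\xi,g\eta)=\alpha(g,\xi)T(\xi,\eta)\alpha(g,\eta)^*.
\end{equation}
Its \emph{holonomy} is
\[
h(\xi,\zeta,\eta)=T(\xi,\zeta)T(\zeta,\eta)T(\eta,\xi),
\]
and it is \emph{flat} if $h=1$. A measurable map $A:B\to M_m(\CC)$ is \emph{equivariant} if $A(g\xi)=\alpha(g,\xi)A(\xi)\alpha(g,\xi)^*$. It is \emph{parallel} if in addition $A(\xi)T(\xi,\eta)=T(\xi,\eta)A(\eta)$. The connection is \emph{simple} if every equivariant map is a constant multiple of the identity.
\end{definition}

The holonomy satisfies
\begin{equation}\label{eq:holonomy}
h(\xi,\eta,\zeta)=h(\xi,\zeta,\eta)^{-1},\qquad h(g\xi,g\zeta,g\eta)=\alpha(g,\xi)h(\xi,\zeta,\eta)\alpha(g,\xi)^*.
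\end{equation}
By ergodicity, the norm and the eigenvalues of an equivariant map are constant. A parallel projection therefore has constant rank, and a measurable choice of orthonormal bases in its range and kernel splits the connection as a direct sum.

\begin{prop}\label{prop:construction}
Let $f:\G\to\U(n)$ satisfy $\hs{f(gh)-f(g)f(h)}\leq D$ for all $g,h$. Then there are
\begin{itemize}
\item a unitary cocycle $\alpha$ on a separable Hilbert space $H$,
\item isometries $V_\xi(a):\CC^n\to H$ for $a\in\G$, measurable in $\xi\in B$,
\item an equivariant field of projections $p(\xi)$ on $H$, of constant rank at most $n+16D^2$,
\item a measurable field of partial isometries $T(\xi,\eta)$ on $H$ satisfying \eqref{eq:connection}, with initial projection $p(\eta)$ and final projection $p(\xi)$,
\end{itemize}
such that for all $a,b,g\in\G$,
\begin{gather}
\alpha(g,\xi)V_\xi(a)=V_{g\xi}(ga),\label{eq:Vequiv}\\
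\hs{V_\xi(b)-V_\xi(a)f(a^{-1}b)}\leq D,\label{eq:Vclose}\\
\hs{T(\xi,\eta)-V_\xi(a)V_\eta(a)^*}\leq4D.\label{eq:Tclose}
\end{gather}
The restriction of $(\alpha,T)$ to the range of $p$ is a connection whose holonomy satisfies $\hs{h-1}\leq12D$.
\end{prop}

\begin{proof}
Apply the map $\mathsf M$ entrywise to define
\[
K_\xi(a,b)=\mathsf M\big(s\mapsto f(s^{-1}a)^*f(s^{-1}b)\big)(\xi)\in M_n(\CC).
\]
For almost every $\xi$ this is a positive definite kernel on $\G$, with $K_\xi(a,a)=1$ and $K_{g\xi}(ga,gb)=K_\xi(a,b)$. The GNS construction gives a measurable field of Hilbert spaces $H_\xi$ and isometries $V_\xi(a):\CC^n\to H_\xi$ with total range, such that $V_\xi(a)^*V_\xi(b)=K_\xi(a,b)$. Formula \eqref{eq:Vequiv} defines unitaries $\alpha(g,\xi):H_\xi\to H_{g\xi}$ satisfying the cocycle identity. By ergodicity $\dim H_\xi$ is constant, so we may identify all $H_\xi$ measurably with one space $H$. Expanding the square gives
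\[
\hs{V_\xi(b)-V_\xi(a)f(a^{-1}b)}^2=\mathsf M\big(s\mapsto\hs{f(s^{-1}b)-f(s^{-1}a)f(a^{-1}b)}^2\big)(\xi)\leq D^2,
\]
which is \eqref{eq:Vclose}.

Put $W_a(\xi,\eta)=V_\xi(a)V_\eta(a)^*$, a partial isometry of rank $n$. By \eqref{eq:Vclose}, the set $\{W_a(\xi,\eta):a\in\G\}$ has diameter at most $2D$ in the Hilbert--Schmidt norm. Let $T_0(\xi,\eta)$ be its circumcenter. Then $T_0$ satisfies \eqref{eq:connection}, and $\hs{T_0-W_a}\leq2D$ for all $a$. By Lemma \ref{lem:ergodic},
\[
T_0(\xi,\eta)T_0(\xi,\eta)^*=Q(\xi)
\]
does not depend on $\eta$. Consequently $T_0(\xi,\eta)^*T_0(\xi,\eta)=Q(\eta)$. Let $p(\xi)=1_{[1/4,\infty)}(Q(\xi))$. This field is equivariant, so it has constant finite rank.

Obtain $T$ from $T_0$ by replacing the singular values which are at least $1/2$ by $1$, and the others by $0$. Then $T$ satisfies \eqref{eq:connection}, and it has the stated initial and final projections. By \eqref{eq:mirsky},
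\[
\hs{T-T_0}^2=\sum_i\operatorname{dist}\big(s_i(T_0),\{0,1\}\big)^2\leq\hs{T_0-W_a}^2.
\]
This gives \eqref{eq:Tclose}. Another application of \eqref{eq:mirsky} gives $|\rank p-n|\leq\hs{T-W_a}^2\leq16D^2$.

Finally, $W_e(\xi,\zeta)W_e(\zeta,\eta)=W_e(\xi,\eta)$. Using \eqref{eq:Tclose} three times, we get
\[
\hs{T(\xi,\zeta)T(\zeta,\eta)-T(\xi,\eta)}\leq12D.
\]
The left side equals $\hs{h(\xi,\zeta,\eta)-1}$ computed on the range of $p(\xi)$.
\end{proof}

\section{Technical Results}\label{sec:technical}

This section is devoted to the following theorem. The word $w$ does not enter the estimate.

\begin{thm}\label{thm:flat}
Assume that \eqref{eq:PL} holds for some $1\neq w\in\mathbb F_r$. Let $(\alpha,T)$ be a connection whose holonomy satisfies $\hs{h-1}\leq R$. Then there is a parallel projection $q$ with $\rank(1-q)\leq R^2$ such that the restriction of $(\alpha,T)$ to the range of $q$ is flat.
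\end{thm}

We first reduce to simple connections.

\begin{lem}\label{lem:decomposition}
Every connection is a direct sum of connections, each of which is either simple or has $\Tr h=0$ almost everywhere.
\end{lem}

\begin{proof}
A self-adjoint parallel map which is not a constant scalar has a proper non-zero parallel spectral projection. By induction on the rank, we may therefore assume that all parallel maps are constant scalars.

Let $\mathcal A$ be the $*$-algebra of equivariant maps. For $A\in\mathcal A$, Lemma \ref{lem:ergodic} shows that
\[
\Phi(A)(\xi):=T(\xi,\eta)A(\eta)T(\eta,\xi)
\]
does not depend on $\eta$. Thus $\Phi$ is a $*$-automorphism of $\mathcal A$ with $\Phi^2=\mathrm{id}$, and its fixed points are the parallel maps. If $\Phi=\mathrm{id}$, the connection is simple.

Otherwise there is a non-zero self-adjoint $u\in\mathcal A$ with $\Phi(u)=-u$. Then $u^2$ is parallel, hence a positive scalar, so $u$ is invertible. Using $T(\xi,\eta)u(\eta)=-u(\xi)T(\xi,\eta)$ three times, we see that $h(\xi,\zeta,\eta)$ anticommutes with $u(\xi)$. Its trace is therefore zero.
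\end{proof}

Let $(\alpha_j,T_j)_{j\in J}$ be a finite family of connections of ranks $m_j\geq1$, with holonomies $h_j$. Let $\tr$ denote the normalized trace on a matrix algebra, and put
\[
d_j=1-\re\tr h_j:B^3\to[0,2].
\]
Let $\mathcal K\subset\mathbb R^J$ be the convex hull of the essential range of $d=(d_j)_{j\in J}$. It is compact.

\begin{definition}
Positive numbers $(\lambda_j)_{j\in J}$ are \emph{balanced weights} for the family if the maximum
\[
\delta=\max_{d\in\mathcal K}\sum_j\lambda_jd_j
\]
is attained at a point $\bar d\in\mathcal K$ such that $\bar d_j\leq1/2$ for every $j$.
\end{definition}

For the next two results, fix a non-empty finite family of \emph{simple} connections with balanced weights. Write $(\alpha,T)$ for its direct sum and $h$ for the holonomy. All three take values in $\mathcal D=\bigoplus_jM_{m_j}(\CC)$. For $E$ in the operator norm unit ball $\mathcal D_1$, set
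\[
\Delta(E)=\sum_j\lambda_j(1-\re\tr E_j).
\]
The function $\Delta$ is affine, invariant under unitary conjugation in $\mathcal D$, non-negative, and zero only at $E=1$. Also $\Delta(h)\leq\delta$ almost everywhere. Define
\[
\Psi(\xi,\eta,E)=\int_B\big(\Delta(h(\xi,\zeta,\eta)E)-\delta\big)_+\,d\nu(\zeta).
\]
This function is measurable in $(\xi,\eta)$, and continuous and convex in $E$.

The following lemma says that the holonomies of the triangles with a given side cannot all be multiplied by a common factor without violating the bound $\delta$.

\begin{lem}\label{lem:center}
\leavevmode
\begin{enumerate}
\item For almost every $(\xi,\eta)$, the only $E\in\mathcal D_1$ with $\Psi(\xi,\eta,E)=0$ is $E=1$.
\item Let $(\xi_t,\eta_t,E_t,\zeta_t)$ be random variables with $E_t\in\mathcal D_1$. Suppose that $(\xi_t,\eta_t)$ has law $\nu^2$, and that $\zeta_t$ has law $\nu$ and is independent of $(\xi_t,\eta_t,E_t)$. If
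\[
\EE\big(\Delta(h(\xi_t,\zeta_t,\eta_t)E_t)-\delta\big)_+\longrightarrow0,
\]
then $\EE\hs{E_t-1}\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $0<\varepsilon\leq\max_{\mathcal D_1}\Delta$, and let
\[
\theta_\varepsilon(\xi,\eta)=\min\{\Psi(\xi,\eta,E):E\in\mathcal D_1,\ \Delta(E)\geq\varepsilon\}.
\]
We claim that $\theta_\varepsilon>0$ almost everywhere. Consider the compact convex sets
\[
\mathcal C(\xi,\eta)=\{E\in\mathcal D_1:\Delta(E)\geq\varepsilon,\ \Psi(\xi,\eta,E)=0\}.
\]
The condition $\Psi=0$ depends only on the measure class of $\nu$. Hence \eqref{eq:holonomy} gives
\[
\mathcal C(g\xi,g\eta)=\alpha(g,\xi)\,\mathcal C(\xi,\eta)\,\alpha(g,\xi)^*.
\]
If the claim fails, then by ergodicity $\mathcal C(\xi,\eta)$ is non-empty almost everywhere. Let $E(\xi,\eta)$ be its unique element of least Hilbert--Schmidt norm. This is a measurable function, by the measurable maximum theorem \cite[Theorem 18.19]{AB}. By Lemma \ref{lem:ergodic} it does not depend on $\eta$, so each block $E_j$ is an equivariant map. By simplicity, $E_j=z_j1$ for a constant $z_j$ with $|z_j|\leq1$. We conclude that
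\[
\sum_j\lambda_j\big(1-\re(z_j\tr h_j(\xi,\zeta,\eta))\big)\leq\delta
\]
almost everywhere on $B^3$.

Exchanging $\zeta$ and $\eta$ replaces $\tr h_j$ by its complex conjugate. Averaging the two resulting inequalities gives
\[
\sum_j\lambda_j\big(1-(\re z_j)(1-d_j)\big)\leq\delta.
\]
This is affine in $d$, so it holds on all of $\mathcal K$. At $\bar d$, where $\sum_j\lambda_j\bar d_j=\delta$, it becomes
\[
\sum_j\lambda_j(1-\re z_j)(1-\bar d_j)\leq0.
\]
Since $\bar d_j\leq1/2$, the left side is at least $\Delta(E)/2\geq\varepsilon/2$. This contradiction proves the claim. Letting $\varepsilon\to0$ along a sequence gives (1).

For (2), independence turns the hypothesis into $\EE\Psi(\xi_t,\eta_t,E_t)\to0$. For every $c>0$,
\[
\PP(\Delta(E_t)\geq\varepsilon)\leq\nu^2(\theta_\varepsilon\leq c)+c^{-1}\EE\Psi(\xi_t,\eta_t,E_t).
\]
Let $t\to\infty$ and then $c\to0$. This shows that $\Delta(E_t)\to0$ in probability. The conclusion follows because $\mathcal D_1$ is compact and $\Delta$ vanishes only at $1$.
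\end{proof}

We can now make use of the law.

\begin{prop}\label{prop:polygon}
Assume that \eqref{eq:PL} holds for some $1\neq w\in\mathbb F_r$. Then every finite family of simple connections which admits balanced weights consists of flat connections.
\end{prop}

\begin{proof}
We keep the notation above. Write each $x_t^{(a)}$, $1\leq a\leq r$, as a product of two independent elements with laws $\mu^{*\lfloor t/2\rfloor}$ and $\mu^{*\lceil t/2\rceil}$. Substituting into the reduced form of $w$ gives
\[
w(x_t^{(1)},\dots,x_t^{(r)})=s_1s_2\cdots s_\ell,\qquad \ell=2|w|\geq2,
\]
where each $s_i$ is one of $2r$ independent variables or the inverse of one. Because $w$ is reduced, consecutive factors come from different variables. So for $0<i<\ell$ the elements $s_i^{-1}$ and $s_{i+1}$ are independent, and each has law $\mu^{*t'}$ for some $t'\geq\lfloor t/2\rfloor$. Factors which are not consecutive may be dependent.

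Put $\gamma_0=e$ and $\gamma_i=s_1\cdots s_i$. Let $Y_0,\dots,Y_\ell,Y_0',\dots,Y_\ell'$ have law $\nu$ and be independent of each other and of $(s_1,\dots,s_\ell)$. Define
\[
Z_i=\gamma_iY_i,\qquad Z_i'=\gamma_iY_i',\qquad T_{ij}=T(Z_i,Z_j)\quad(i\neq j).
\]
Given $(s_1,\dots,s_\ell)$, the points $Z_i,Z_i'$ are independent with laws equivalent to $\nu$. Thus identities which hold almost everywhere on powers of $B$ hold almost surely at these points. For $0<i<\ell$ let
\[
u_i=h(Z_i,Z_{i-1}',Z_{i+1}').
\]
Among the unprimed variables $Y_0,\dots,Y_\ell$, the unitary $u_i$ involves only $Y_i$.

For random unitaries in $\mathcal D$ depending on $t$, write $A\approx A'$ if $\EE\hs{A-A'}\to0$ as $t\to\infty$. This relation is compatible with products and inverses.

\medskip
\noindent{\bf Claim 1.} {\it For $0<i<\ell$ we have $u_i\approx h(Z_i,Z_{i-1},Z_{i+1})$.}
\medskip

By \eqref{eq:holonomy}, conjugating both sides by the same unitary reduces this to
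\[
h(Y_i,s_i^{-1}Y_{i-1}',s_{i+1}Y_{i+1}')\approx h(Y_i,s_i^{-1}Y_{i-1},s_{i+1}Y_{i+1}).
\]
The pair $(Y_i,s_{i+1}Y_{i+1}')$ has law $\nu^2$ and is independent of $(s_i,Y_{i-1},Y_{i-1}')$. Hence Proposition \ref{prop:boundary}(2) allows us to replace $Y_{i-1}'$ by $Y_{i-1}$. In the same way we then replace $Y_{i+1}'$ by $Y_{i+1}$. $\blacksquare$

\medskip
\noindent{\bf Claim 2.} {\it For all $0\leq j<i<k\leq\ell$ we have $T_{jk}\approx T_{ji}u_iT_{ik}$.}
\medskip

We use induction on $k-j$. The identity $T_{jk}=T_{ji}\,h(Z_i,Z_j,Z_k)\,T_{ik}$ shows that the case $k-j=2$ is Claim 1. Let $k-j\geq3$, and put $S_i=T_{ji}u_iT_{ik}$ for $j<i<k$. If $j<i<l<k$, the induction hypothesis for the intervals $[i,k]$ and $[j,l]$ gives
\begin{equation}\label{eq:S}
S_i\approx T_{ji}u_iT_{il}u_lT_{lk}\approx T_{jl}u_lT_{lk}=S_l.
\end{equation}
From now on take $i=j+1$ and $l=j+2$, and set $E=S_lT_{kj}$. By \eqref{eq:S}, it suffices to prove that $E\approx1$. Note that $E$ does not involve $Y_i$.

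By \eqref{eq:S} we have $E\approx T_{ji}u_iT_{ik}T_{kj}$. The case of the interval $[j,l]$ gives $T_{lj}\approx T_{li}u_i^{-1}T_{ij}$, and so
\[
h(Z_j,Z_i,Z_l)=T_{ji}T_{il}T_{lj}\approx T_{ji}u_i^{-1}T_{ij}.
\]
Multiplying these two relations, we find
\[
h(Z_j,Z_i,Z_l)\,E\approx T_{ji}T_{ik}T_{kj}=h(Z_j,Z_i,Z_k).
\]
The right side has $\Delta\leq\delta$ almost surely. Therefore
\begin{equation}\label{eq:excess}
\EE\big(\Delta(h(Z_j,Z_i,Z_l)E)-\delta\big)_+\longrightarrow0.
\end{equation}

Now translate by $\gamma_i^{-1}$. Put
\[
\xi_t=s_i^{-1}Y_j,\qquad\zeta_t=Y_i,\qquad\eta_t=s_{i+1}Y_l,\qquad E_t=\alpha(\gamma_i,\xi_t)^*E\,\alpha(\gamma_i,\xi_t).
\]
Then $(Z_j,Z_i,Z_l)=\gamma_i(\xi_t,\zeta_t,\eta_t)$. The pair $(\xi_t,\eta_t)$ has law $\nu^2$, and $\zeta_t$ is independent of $(\xi_t,\eta_t,E_t)$. By \eqref{eq:holonomy} and \eqref{eq:excess}, Lemma \ref{lem:center}(2) applies. It gives $E_t\approx1$, and hence $E\approx1$. $\blacksquare$

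\medskip
Let $\mathcal E_t$ be the event $\gamma_\ell\in N$. By \eqref{eq:PL}, its probability is bounded away from zero along a sequence of times. On $\mathcal E_t$ we have $Z_0=Y_0$ and $Z_\ell=Y_\ell$. Claim 2 for $(j,i,k)=(0,1,\ell)$ therefore yields
\[
\EE\Big[1_{\mathcal E_t}\hs{T(Y_0,Y_\ell)-T(Y_0,Z_1)u_1T(Z_1,Y_\ell)}\Big]\longrightarrow0.
\]
The pair $(Y_0,Y_\ell)$ is independent of $(1_{\mathcal E_t},Z_1,u_1)$. By Fubini's theorem, $T$ is thus a limit in $L^1(B^2)$ of kernels of the form $F(\xi)G(\eta)$, with $F$ and $G$ measurable and unitary valued.

Every such kernel satisfies the identity
\[
T(\xi,\zeta)T(\eta,\zeta)^*=T(\xi,\zeta')T(\eta,\zeta')^*
\]
on $B^4$, and the identity passes to the limit. Consequently $h(\xi,\zeta,\eta)=h_0(\xi,\eta)$ does not depend on $\zeta$. It follows that $\Psi(\xi,\eta,h_0(\xi,\eta)^{-1})=0$, and Lemma \ref{lem:center}(1) gives $h_0=1$.
\end{proof}

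\begin{proof}[Proof of Theorem \ref{thm:flat}]
Decompose the connection as in Lemma \ref{lem:decomposition}, with summands of ranks $m_j\geq1$, $j\in J$. Define $d_j$ and $\mathcal K$ as before. Almost everywhere,
\[
\sum_jm_jd_j=\re\Tr(1-h)=\tfrac12\hs{h-1}^2\leq R^2/2,
\]
so $\sum_jm_jd_j\leq R^2/2$ for all $d\in\mathcal K$. On the product of the compact convex sets $\prod_j[0,m_j]$ and $\mathcal K$, consider the function
\[
L(\lambda,d)=\sum_j\lambda_jd_j+\frac12\sum_j(m_j-\lambda_j).
\]
It is affine in each variable. By the minimax theorem there is a point $(\lambda,\bar d)$ such that $\lambda$ minimizes $L(\cdot,\bar d)$ and $\bar d$ maximizes $L(\lambda,\cdot)$.

Let $J_+=\{j:\lambda_j>0\}$. Minimality of $\lambda$ implies $\bar d_j\leq1/2$ for $j\in J_+$. A summand with traceless holonomy has $\bar d_j=1$, so all summands indexed by $J_+$ are simple. The projection of $\mathcal K$ to $\mathbb R^{J_+}$ is the corresponding convex set for this subfamily. Maximality of $\bar d$ then says that $(\lambda_j)_{j\in J_+}$ are balanced weights. By Proposition \ref{prop:polygon}, the summands indexed by $J_+$ are flat.

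Finally,
\[
\frac12\sum_{j\notin J_+}m_j\leq L(\lambda,\bar d)\leq L\big((m_j)_j,\bar d\big)\leq R^2/2.
\]
Take $q$ to be the projection onto the sum of the summands indexed by $J_+$.
\end{proof}

\section{Approximate Representations, Approximate Actions, and Finite Quotients}\label{sec:stability}

\subsection{Stability in the Hilbert--Schmidt norm}

\begin{proof}[Proof of Theorem \ref{main:HS}]
Assume first that $\G$ is countable. Choose $N,\mu,w$ satisfying \eqref{eq:PL}, and let $B$ be as in Section \ref{sec:boundary}. Take $\alpha,V,p,T$ from Proposition \ref{prop:construction}. Theorem \ref{thm:flat}, with $R=12D$, gives a parallel projection $q\leq p$ with $\rank(p-q)\leq144D^2$ on whose range the connection is flat. Put $T'(\xi,\eta)=T(\xi,\eta)q(\eta)$. Then $T'$ satisfies \eqref{eq:connection}, and
\[
T'(\xi,\zeta)T'(\zeta,\eta)=T'(\xi,\eta),\qquad\hs{T-T'}\leq12D.
\]

By Fubini's theorem we can fix $\zeta\in B$ for which the following holds. With $H_0=q(\zeta)H$, the maps $J_\xi=T'(\xi,\zeta)|_{H_0}$ are isometries onto $q(\xi)H$ for almost every $\xi$, and $J_\xi J_\eta^*=T'(\xi,\eta)$ almost everywhere. Note that $\dim H_0\leq n+16D^2$.

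The unitaries $\rho(g,\xi)=J_{g\xi}^*\alpha(g,\xi)J_\xi$ form a cocycle on $H_0$. Equivariance of $T'$ gives $\rho(g,\xi)\rho(g,\eta)^*=1$ almost everywhere. Hence $\rho(g,\xi)=\rho(g)$ is constant, and $\rho$ is a unitary representation of $\G$ with $\rho(g)J_\xi^*=J_{g\xi}^*\alpha(g,\xi)$.

Define $A_\xi(a)=J_\xi^*V_\xi(a):\CC^n\to H_0$. By \eqref{eq:Vequiv} and \eqref{eq:Vclose},
\begin{equation}\label{eq:A}
\rho(g)A_\xi(e)=A_{g\xi}(g),\qquad\hs{A_\xi(g)-A_\xi(e)f(g)}\leq D.
\end{equation}
By \eqref{eq:Tclose} we have $\hs{J_\xi J_\eta^*-V_\xi(e)V_\eta(e)^*}\leq16D$. Fix $\eta$ for which this holds for almost every $\xi$, and put $A=A_\eta(e)$. Multiplying on the right by $V_\eta(e)$, and then on the left by $J_\xi^*$, we obtain
\begin{equation}\label{eq:A2}
\hs{J_\xi A-V_\xi(e)}\leq16D,\qquad\hs{A-A_\xi(e)}\leq16D
\end{equation}
for almost every $\xi$. The second inequality at $\xi$ and at $g\xi$, together with \eqref{eq:A}, gives
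\[
\hs{\rho(g)A-Af(g)}\leq33D\qquad\text{for all }g\in\G.
\]

Let $m=\max(n,\dim H_0)$. Add a trivial summand to $\rho$, if necessary, so that it acts on $\CC^m$. The first inequality in \eqref{eq:A2} and \eqref{eq:mirsky} give $\sum_{i=1}^n(1-s_i(A))^2\leq(16D)^2$. By polar decomposition there is an isometry $W:\CC^n\to\CC^m$ with $\hs{A-W}\leq16D$. Therefore
\[
\hs{\rho(g)W-Wf(g)}\leq65D.
\]
After conjugating $\rho$, we may assume that $W$ is the standard inclusion. Each of the last $m-n$ columns of $\rho(g)-f(g)\oplus1$ has norm at most $2$. Hence
\[
\hs{\rho(g)-f(g)\oplus1}^2\leq(65D)^2+4\cdot16D^2\leq(66D)^2.
\]

Now let $\G$ be uncountable, so that $\G/N$ satisfies a law. Every countable subgroup $\Lambda$ satisfies condition $\PL$, with the amenable normal subgroup $\Lambda\cap N$. We thus have representations $\rho_\Lambda:\Lambda\to\U(m_\Lambda)$ obeying the stated bounds. Choose an ultrafilter on the directed set of countable subgroups which contains all its tails. Along it $m_\Lambda$ is constant, and the pointwise limit of the $\rho_\Lambda$ is the required representation.
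\end{proof}

\subsection{Stability in permutations}
We identify permutations of a finite set $\Omega$ with their matrices on $\ell^2(\Omega)$, so that
\[
\hs{\sigma-\tau}^2=2\,|\{x:\sigma x\neq\tau x\}|.
\]
The next proposition converts a representation which is uniformly close to permutation matrices into an action. The basis is recovered as the set of vectors which a certain linear map copies. The dichotomy for inner products is the one behind the no-cloning theorem \cite{WZ}.

\begin{prop}\label{prop:transfer}
Let $\G$ be any group, $\Omega$ a finite set, and $\rho$ a unitary representation of $\G$ on $\ell^2(\Omega)$. Suppose that for each $g\in\G$ there is $\sigma_g\in\Sym(\Omega)$ with $\hs{\rho(g)-\sigma_g}\leq R$. Then $\G$ acts on a set $\Omega'\supset\Omega$ with $|\Omega'\setminus\Omega|\leq10^6R^2$ in such a way that
\[
|\{x\in\Omega:g\cdot x\neq\sigma_gx\}|\leq10^6R^2\qquad\text{for all }g\in\G.
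\]
\end{prop}

\begin{proof}
Let $H=\ell^2(\Omega)$, with basis $(e_x)_{x\in\Omega}$. Let $L_0:H\to H\otimes H$ be the isometry $e_x\mapsto e_x\otimes e_x$. We have $(\sigma_g\otimes\sigma_g)L_0=L_0\sigma_g$, and
\[
\|\rho(g)e_x\otimes\rho(g)e_x-\sigma_ge_x\otimes\sigma_ge_x\|\leq2\|\rho(g)e_x-\sigma_ge_x\|.
\]
It follows that $\hs{(\rho(g)\otimes\rho(g))L_0\rho(g)^{-1}-L_0}\leq3R$ for every $g$. Let $L$ be the circumcenter of this orbit of $L_0$. It intertwines $\rho$ with $\rho\otimes\rho$. Since it lies in the closed convex hull of the orbit, it is a contraction and $\hs{L-L_0}\leq3R$.

Put $\beta=1/100$, and consider the $\rho$-invariant set
\[
\mathcal V=\{v\in H:\|v\|=1,\ \|Lv-v\otimes v\|\leq\beta\}.
\]
Let $v,v'\in\mathcal V$ and $z=\langle v,v'\rangle$. Then $|\langle Lv,Lv'\rangle-z^2|\leq2\beta$. Also $1-\|Lv\|^2\leq2\beta$, and likewise for $v'$. The Cauchy--Schwarz inequality for the positive operator $1-L^*L$ therefore gives $|\langle Lv,Lv'\rangle-z|\leq2\beta$. Hence $|z|\,|1-z|\leq4\beta$, and so $|z|\leq8\beta$ or $|1-z|\leq8\beta$. In terms of distances,
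\[
\|v-v'\|\leq0.4\qquad\text{or}\qquad\|v-v'\|>1.3.
\]
The first alternative is thus a $\G$-invariant equivalence relation on $\mathcal V$. Its classes form a $\G$-set $X$, which is finite by compactness of the unit sphere.

Call $x\in\Omega$ \emph{good} if $e_x\in\mathcal V$. Since $\hs{L-L_0}\leq3R$, at most $9\cdot10^4R^2$ points fail to be good. Sending a good point $x$ to the class of $e_x$ defines an injection $\iota$ into $X$. Let $S$ be its image.

Fix $g$. Call $x$ \emph{regular for $g$} if $x$ and $\sigma_gx$ are good and $\|\rho(g)e_x-e_{\sigma_gx}\|\leq1$. For such $x$ we have
\begin{equation}\label{eq:regular}
g\,\iota(x)=\iota(\sigma_gx).
\end{equation}
The number of points which are not regular for $g$ is at most $(18\cdot10^4+1)R^2\leq R_1$, where $R_1=2\cdot10^5R^2$. In particular $|gS\,\triangle\,S|\leq2R_1$ for all $g$.

Let $\varphi$ be the average of the functions $1_{gS}$ over the finite image of $\G$ in $\Sym(X)$. Then $\|\varphi-1_S\|_{\ell^1(X)}\leq2R_1$. Hence the invariant set $S'=\{\varphi>1/2\}$ satisfies $|S'\,\triangle\,S|\leq4R_1$.

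Set $\Omega'=\Omega\sqcup(S'\setminus S)$. Identify $S'$ with a subset of $\Omega'$ by using $\iota^{-1}$ on $S'\cap S$. Let $\G$ act on this subset as it does on $S'$, and trivially on its complement. If $x$ is regular for $g$ and $\iota(x)\in S'$, then \eqref{eq:regular} shows that $g\cdot x=\sigma_gx$. At most $R_1+4R_1=10^6R^2$ points of $\Omega$ remain. Finally, $|\Omega'\setminus\Omega|\leq4R_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:perm}]
Apply Theorem \ref{main:HS} to the permutation matrices $f(g)$, with $D^2=2k$. We obtain a set $\Omega_1\supset\Omega$ with $|\Omega_1\setminus\Omega|\leq32k$ and a unitary representation $\rho$ on $\ell^2(\Omega_1)$ with $\hs{\rho(g)-\sigma_g}\leq66D$. Here $\sigma_g$ is the extension of $f(g)$ by the identity. Now apply Proposition \ref{prop:transfer} with $R^2=66^2\cdot2k=8712k$. Both the number of added points and the number of disagreements are at most $10^{10}k$.
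\end{proof}

\subsection{Further consequences}
Recall that the \emph{finite residual} of a group is the intersection of its subgroups of finite index. For the groups considered here, uniform approximate homomorphisms cannot detect it.

\begin{prop}\label{prop:residual}
Let $\G$ be a finitely generated group satisfying condition $\PL$, and let $s$ belong to its finite residual. If $f$ is as in Theorem \ref{main:HS}, then $\hs{f(s)-1}\leq66D$. If $f$ is as in Theorem \ref{main:perm}, then $f(s)$ moves at most $Ck$ points.
\end{prop}

\begin{proof}
Finitely generated linear groups are residually finite, by Mal'cev's theorem. Hence $s$ acts trivially in every finite-dimensional representation of $\G$ and on every finite $\G$-set. Apply the two theorems.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:burnside}]
The largest finite quotient $G$ exists by the solution of the restricted Burnside problem \cite{Zel1,Zel2}, and the kernel of $\G\to G$ is the finite residual. As in the preceding proof, it acts trivially in every finite-dimensional representation and on every finite $\G$-set. A Tarski monster is a finitely generated infinite simple group, so it equals its finite residual. Proposition \ref{prop:residual} gives the last assertion.
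\end{proof}

\subsection{Remark on the scope of the method}
Our results assume a bound on the defect at every pair of group elements, and this is essential to the extremal argument of Section \ref{sec:technical}. They do not decide whether free Burnside groups are sofic or hyperlinear, since those notions control the defect only on finite sets.

For amenable groups, the theorem of \cite{DOT} allows arbitrary finite von Neumann algebras as targets. We have used finite dimensionality to split a connection into finitely many summands and to obtain an exact saddle point.

\begin{question}
Does the analogue of Theorem \ref{main:HS} hold for maps into the unitary group of a $\mathrm{II}_1$ factor, with the trace norm?
\end{question}

\end{document}
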